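\documentclass[11pt,a4paper]{amsart}

\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\KK{\mathcal{K}}
\def\yy{\mathfrak{y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Ideal classes of any order in the fields $\QQ(\sqrt{-dp}\,)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Class group, imaginary quadratic field, governing field, modular forms modulo $2$}
\subjclass[2020]{Primary 11R29; Secondary 11R11, 11F33, 11F37.}

\begin{document}

\begin{abstract}
Let $d$ and $m$ be positive integers, with $d$ squarefree. We show that the class group of $\QQ(\sqrt{-dp}\,)$ contains an element of order $m$ for infinitely many primes $p$. If $d>1$, these primes can be taken in either odd residue class modulo $4$.
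\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Nagell \cite{nagell} says that every positive integer is the order of an ideal class in infinitely many imaginary quadratic fields (see also \cite{ac}). The construction gives no control over the factorization of the discriminant. The problem is much harder when only one ramified prime is allowed to vary, that is, for the fields $\QQ(\sqrt{-dp}\,)$ with $d$ fixed and $p$ prime.

In these families most attention has gone to the $2$-part of the class group. Cohn and Lagarias \cite{cl} conjectured that each $2^k$-rank is determined by the splitting of $p$ in a suitable number field, and Stevenhagen \cite{stevenhagen} proved this for the $8$-rank. For the $16$-rank such fields are no longer expected to exist \cite{km-spins}. Milovic \cite{milovic-inf} found infinitely many $p$ with a class of order $16$ when $d=1$, and the density of these primes was later determined for $d=1$ and $d=2$ \cite{koymans,km,milovic}. We know of no published result that reaches order $32$ for any $d$. Smith \cite{smith} determined the distribution of all the $2^k$-ranks over all discriminants, but that theorem does not apply to families of density zero. Classes of large order were obtained in \cite{bl,dmw} by letting \emph{two} ramified primes vary, which leads to a problem of Goldbach type.

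We settle the existence problem for every $d$ and every order.

\begin{theorem}\label{T1}
Let $d\geq 1$ be squarefree and let $m\geq 1$. There are infinitely many primes $p\equiv 1\pmod 8$ such that the class group of $\QQ(\sqrt{-dp}\,)$ contains an element of order $m$.
\end{theorem}

To describe the proof, suppose that $d>1$. The ideal classes come from solutions of $dz^2+px^2=y^j$, where $y$ is an auxiliary prime. A certain divisor function $\nu(n)$ can be odd only if $n$ is a square or a prime times a square. Modulo $2$, the sum of $\nu(y^j-dz^2)$ over suitable $z$ is a Fourier coefficient of a modular form, so its parity depends only on the Frobenius class of $y$ in some number field $L$. The contribution of the squares can be computed in $\QQ(\sqrt{-d}\,)$. It depends on the Frobenius class of $y$ in a field with more ramification than $L$ can have. The squares therefore cannot account for the whole sum, and a prime must make up the difference.

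The use of an odd divisor sum to produce a prime times a square goes back to Bouniakowsky and Liouville (see \cite[Chapter X]{dickson}). The dependence of Fourier coefficients on Frobenius classes is used as in Serre \cite{serre}. What we add is the comparison between the whole sum and its degenerate terms.

\subsection*{Heuristic}
One expects a positive proportion of the primes to satisfy the conclusion of Theorem \ref{T1}. However, the usual construction with $y^m-z^2$ supplies only about $X^{1/2+1/m}$ integers up to $X$. For large $m$ this is far sparser than the sequence $a^2+b^4$ of Friedlander and Iwaniec \cite{fi}, on which \cite{milovic-inf} relies, and a sieve is unlikely to find primes in it. On the other hand, for a given large $y$, many of the numbers $y^j-dz^2$ should be a prime times a square, and there is no reason for their number to be always even. We prove only that it is sometimes odd. For this reason we do not obtain a positive density. The finiteness of the sum over $z$ is also essential, and we say nothing about real quadratic fields.

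\medskip

In Section \ref{S3} we treat the other residue class modulo $4$. There the degenerate terms come from the real field $\QQ(\sqrt d\,)$, and they are detected at an infinite place.

\begin{theorem}\label{T2}
Let $d>1$ be squarefree and let $m\geq 1$. There are infinitely many primes $p\equiv 7\pmod 8$ such that the class group of $\QQ(\sqrt{-dp}\,)$ contains an element of order $m$.
\end{theorem}

The hypothesis $d>1$ is needed, because $\QQ(\sqrt{-p}\,)$ has odd class number when $p\equiv 3\pmod 4$. With this one exception, the two theorems show that no $2^k$-rank is eventually zero in any of the Cohn--Lagarias families of negative fundamental discriminants.

\medskip

Throughout, $v_p$ is the $p$-adic valuation and $\OO_K$ is the ring of integers of $K$. We put $q=\exp(2\pi i\tau)$ and $\theta(\tau)=\sum_{w\in\ZZ}q^{w^2}$, and we write $E_2$ for the quasimodular Eisenstein series of weight $2$. We fix an isomorphism $\CC\simeq\overline{\QQ}_2$ and use it to read congruences between complex numbers modulo powers of $2$.

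\section{Proof of Theorem \ref{T1}}\label{S2}

Class groups are finite and $m$ may be replaced by any of its multiples. Hence, in both theorems, it is enough to find one prime $p$ for each $m$. We put $J=6m$ and denote by $\KK$ the set of odd squarefree divisors of $J$. All the numbers $J/k$ with $k\in\KK$ are even.

\medskip

We first study the equation that produces the ideal classes, in a form that will also serve in Section \ref{S3}. Let $A,B\geq 1$ and $e\in\{1,2\}$ be integers such that
\begin{equation}\label{eq:ABe}
AB=4^bd \text{ for some } b\geq 0,\qquad Ae \text{ is not a square},\qquad AB \text{ is odd if } e=2.
\end{equation}
Let $y\nmid 2d$ be a prime, let $p\neq y$ be an odd prime, and put $K=\QQ(\sqrt{-dp}\,)$. A \emph{solution of level} $j\geq 1$ is a pair of positive integers $(z,x)$ with
\begin{equation}\label{eq:sol}
Az^2+Bpx^2=ey^j,\qquad y\nmid z.
\end{equation}
To a solution we attach $\eta=(z\sqrt A+x\sqrt{-Bp}\,)/\sqrt e$. Its real part is irrational, so $\eta\notin K$. Its square
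\begin{equation}\label{eq:eta}
\eta^2=y^j+\frac 2e\Big(zx\sqrt{-ABp}-Bpx^2\Big)
\end{equation}
lies in $\OO_K$, has norm $y^{2j}$, and has trace $4Az^2/e-2y^j$, which is prime to $y$. It follows that $y$ splits in $K$ and that $(\eta^2)=\yy^{2j}$ for a prime $\yy$ above $y$.

\begin{lemma}\label{L:class}
Let $p\nmid 2dJy$. Count the solutions of \eqref{eq:sol} at the levels $J/k$, $k\in\KK$, for which $v_p(x)$ is even, possibly prescribing also the parity of $z$ or of $x$. If the total is odd, then the class group of $K$ contains an element of order $m$.
\end{lemma}

\begin{proof}
Let $G$ be the set of complex numbers $\eta$ of one of the two kinds
\[
u+w\sqrt{-ABp},\qquad \frac{z\sqrt A+x\sqrt{-Bp}}{\sqrt e}\qquad (u,w,z,x\in\ZZ)
\]
such that $\eta\bar\eta=y^j$ for some $j\geq 0$, which we call the level of $\eta$. For the second kind $z\neq 0$, so the two kinds are disjoint. If $e=2$, then $z$ and $x$ are odd. It follows that $G$ is closed under multiplication, and that a product is of the second kind when exactly one of its two factors is. The only elements of level $0$ are $\pm1$, since $Ae$ is not a square.

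Extend $v_y$ to a valuation $v$ of $\overline\QQ$ and let $G^+=\{\eta\in G: v(\eta)=0\}$. Suppose that $\eta_1,\eta_2\in G^+$ have levels $j_1\geq j_2$. Then $\eta_1\bar\eta_2$ and its complex conjugate both have valuation at least $j_2$. As $y\nmid 2ABp$, the two integer coordinates of $\eta_1\bar\eta_2$ are divisible by $y^{j_2}$. Hence $\eta_1/\eta_2\in G^+$. Repeated division now gives
\[
G^+=\{\pm\eta_0^k: k\geq 0\},
\]
where $\eta_0\in G^+$ has the least positive level, say $j_0$.

Let $\eta\in G$ be of the second kind and of positive level. Then $y\nmid z$ if and only if one of $\eta,\bar\eta$ lies in $G^+$, and they cannot both do so. Thus the solutions of \eqref{eq:sol} correspond bijectively to the elements of $G^+$ of the second kind, taken up to sign. Since a solution exists, $\eta_0$ is of the second kind. So there is exactly one solution at each odd multiple of $j_0$, and there is none at any other level.

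For odd $k$, let $z_k,x_k$ be the coordinates of $\eta_0^k$. Their parities do not depend on $k$. For $e=2$ this is clear, and for $e=1$ it holds because \eqref{eq:eta} gives $\eta_0^2\in 1+2\ZZ[\sqrt{-ABp}\,]$. By the binomial theorem,
\[
e^{(k-1)/2}\,x_k/x_1\equiv k\,(Az_1^2)^{(k-1)/2}\pmod p,
\]
so $v_p(x_k)=v_p(x_1)$ whenever $k\mid J$. Consequently all the solutions at the levels in the statement are counted as soon as one of them is. In that case $J/j_0$ is an odd integer, and the total is the number of its squarefree divisors. The total being odd, we conclude that $j_0=J$.

Write $(\eta_0^2)=\yy^{2J}$ and let $n$ be the order of the class of $\yy$. If $\yy^J=(\beta)$, then $\eta_0^2=\pm\beta^2$, so that $\eta_0$ or $i\eta_0$ lies in $K$. Both have irrational real part, so this is impossible. Thus $n$ divides $2J$ but not $J$, and $v_2(n)>v_2(J)$.

Now let $\yy^n=(\beta)$. The group $(\OO_K/2^{b+1})^\times$ has order dividing $3\cdot 2^s$ for some $s$, and $\ZZ[\sqrt{-ABp}\,]$ contains $2^{b+1}\OO_K$. Hence $\beta^{3\cdot 2^s}\in G^+$, and comparing levels gives $J\mid 3\cdot 2^sn$. Altogether $J\mid 3n$, and so $m\mid n$.
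\end{proof}

The next lemma contains what we need about Fourier coefficients.

\begin{lemma}\label{L:frob}
Let $g=\sum c(N)q^N$ belong to $M_2(\Gamma_1(M))+\CC E_2$. There is a finite Galois extension $L/\QQ$, unramified outside $2M$, such that the following hold for all primes $y\nmid 2M$ and all $j\geq 0$.

$(i)$ The class of $c(ey^j)$ modulo $4$ depends only on $j$ and on the Frobenius class of $y$ in $L$. If $y$ splits completely in $L$, then $c(ey^j)\equiv (j+1)c(e)\pmod 4$.

$(ii)$ Suppose that $r$ is an odd prime exactly dividing $M$, that $\chi$ is the Legendre symbol modulo $r$, and that $g\in M_2(\Gamma_0(M))+M_2(\Gamma_0(M),\chi)$. Then $L$ can be chosen so that its ramification index at $r$ is a power of $2$.
\end{lemma}

\begin{proof}
Write $g$ as a finite sum of forms $f=\sum c_f(N)q^N$, each an eigenform for the Hecke and diamond operators away from $M$. Each $f$ has a Galois representation $\rho_f$, unramified outside $2M$, with values in $\mathrm{GL}_2$ of the ring of integers of a finite extension of $\QQ_2$. The Hecke relations give
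\[
c(ey^j)=\sum_f c_f(e)\,\Tr \mathrm{Sym}^j\rho_f(\mathrm{Frob}_y).
\]
Choose $s$ such that $2^sc_f(e)\equiv 0\pmod 4$ for every $f$, and let $L$ be the field cut out by all the $\rho_f$ modulo $2^s$. This proves $(i)$.

In $(ii)$ we may take each $f$ to have character $1$ or $\chi$. Since $r^2\nmid M$, the restriction of $\rho_f$ to an inertia group at $r$ is unipotent in the first case and is $1\oplus\chi$ in the second. For cusp forms this is \cite[Theorem 3.1]{ddt}. For Eisenstein series it holds because at most one of the two characters involved is ramified at $r$. In every case the image of inertia is a pro-$2$ group.
\end{proof}

For the rest of this section we take
\[
(A,B,e)=
\begin{cases}
(4^{v_2(J)+1}d,\,1,\,1) & \text{if } d>1,\\
(1,\,1,\,2) & \text{if } d=1.
\end{cases}
\]
This satisfies \eqref{eq:ABe}. By quadratic reciprocity and Dirichlet's theorem, there are arbitrarily large primes $r\nmid 2dJ$ whose Legendre symbol $\chi$ satisfies
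\begin{equation}\label{eq:r}
\chi(-1)=1,\qquad \chi(Ae)=-1,\qquad \chi(p)=1\ \text{ for all primes } p\mid J,\ p\nmid 2d.
\end{equation}
We fix such an $r$, large in terms of $J$. Let $\nu(n)$ be the number of positive divisors $\delta$ of $n$ with $\chi(\delta)=-1$, and put $\nu(n)=0$ for $n\leq 0$.

If $n_1,n_2$ are coprime to each other and to $r$, then
\[
\nu(n_1n_2)\equiv \nu(n_1)\sigma_0(n_2)+\sigma_0(n_1)\nu(n_2)\pmod 2,
\]
where $\sigma_0$ counts all positive divisors. Moreover, $\nu(p^i)=\lceil i/2\rceil$ if $\chi(p)=-1$, and $\nu(p^i)=0$ if $\chi(p)=1$. For $n\geq 1$ prime to $r$ we deduce that $\nu(n)$ is odd exactly in the two cases
\begin{equation}\label{eq:nu}
\begin{aligned}
&n=x^2,&&\chi(x)=-1;\\
&n=px^2,&& p\text{ prime},\quad \chi(p)=-1,\quad v_p(x)\text{ even}.
\end{aligned}
\end{equation}

We now build a modular form out of $\nu$. Let $\psi$ be the nontrivial character modulo $4$. For an odd primitive character $\varphi$, let $E_\varphi$ be the Eisenstein series of weight $1$ whose $n$th coefficient is $\sum_{\delta\mid n}\varphi(\delta)$ for $n\geq 1$. Put
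\[
\Theta(\tau)=\theta(4A\tau)\,\frac{\theta(A\tau)-\theta(4A\tau)}2=\sum_{\substack{z>0\\ z\text{ odd}}}\ \sum_{w\in\ZZ}q^{A(z^2+4w^2)},
\]
which lies in $M_1(\Gamma_0(16A),\psi)$, and define
\[
g(\tau)=\Theta(\tau)\cdot\frac{E_\psi(\tau)-E_\psi(r\tau)-E_{\psi\chi}(\tau)}2=\sum_N c(N)q^N.
\]
Then $g$ satisfies the hypothesis of Lemma \ref{L:frob}$(ii)$ with $M=16Ar$.

For $n\geq 1$, the $n$th coefficient of the second factor is the sum of $\psi(\delta)$ over the divisors $\delta$ of $n$ with $\chi(\delta)=-1$. It is an integer, and it is congruent to $\nu(n)$ modulo $2$ when $n$ is odd. The constant term of this factor does not contribute to $c(ey^j)$, because $ey^j$ is not an odd multiple of $A$. Pairing $w$ with $-w$, we see that $c(ey^j)$ is an integer and that
\begin{equation}\label{eq:c}
c(ey^j)\equiv\sum_{\substack{z>0\\ z\text{ odd}}}\nu(ey^j-Az^2)\pmod 2.
\end{equation}

Let $P_j(y)$ be the number of triples $(p,z,x)$ such that $\chi(p)=-1$ and $(z,x)$ is a solution of \eqref{eq:sol} of level $j$, with $z$ odd and $v_p(x)$ even. Let $F=\QQ(\sqrt{-d}\,)$. We call $\pi\in\OO_F$ \emph{admissible} if $\pi\equiv 1+2\sqrt{-d}\pmod 8$ and the norm of $\pi$ is a prime $y\nmid 2d$ with $y\equiv 1\pmod r$. Such a $\pi$ lies in $\ZZ[\sqrt{-d}\,]$.

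\begin{lemma}\label{L:parity}
Let $\pi$ be admissible, of norm $y$, and let $j=J/k$ with $k\in\KK$. Then
\[
(-1)^{c(ey^j)+c(ey^{j-2})+P_j(y)}=\chi(\re \pi^{ej}).
\]
Every prime $p$ counted by $P_j(y)$ satisfies $p\equiv 1\pmod 8$ and $p\nmid 2dJy$.
\end{lemma}

\begin{proof}
Since $\chi(y)=1$, we have $\nu(y^2n)\equiv\nu(n)\pmod 2$. By \eqref{eq:c}, the number $c(ey^j)+c(ey^{j-2})$ is therefore congruent to the sum of $\nu(n)$ over the positive integers
\[
n=ey^j-Az^2,\qquad z>0\text{ odd},\quad y\nmid z.
\]
Each such $n$ is prime to $dy$. It is $1$ modulo $8$ because $j$ is even, and it is prime to $r$ because $\chi(Ae)=-1$. So \eqref{eq:nu} applies, and the $n$ that are not squares contribute $P_j(y)$ modulo $2$. The last assertion of the lemma follows from these remarks and \eqref{eq:r}. It remains to show that the product of $\chi(x)$ over the terms with $n=x^2$ is $\chi(\re\pi^{ej})$.

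Suppose that $d>1$. If $n=x^2$, then $x+z\sqrt{-A}$ has norm $y^j$ and is not divisible by $y$. It is therefore a unit times $\pi^j$ or $\bar\pi^j$. The unit is $1$ modulo $2$, so it is $\pm 1$. Thus there is at most one such term, and it has $x=|\re\pi^j|$. To see that this term occurs, write $\pi^j=X+Z\sqrt{-d}$. Starting from $\pi$, each squaring raises the $2$-adic valuation of the coefficient of $\sqrt{-d}$ by one, and an odd power leaves it unchanged. Hence $v_2(Z)=v_2(J)+1$, and $dZ^2=Az^2$ with $z$ odd. Also $y\nmid z$, since $y\nmid\pi^j$.

Suppose that $d=1$. If $n=x^2$, then $x+zi$ is a unit times $(1+i)\pi^j$ or its conjugate. This gives exactly two terms, which differ by exchanging $x$ and $z$. Squaring $x+zi$ shows that $xz=|\re\pi^{2j}|$.

In both cases the claim follows, because $\chi$ is even.
\end{proof}

We now show that the right-hand side of Lemma \ref{L:parity} is not governed by a field like $L$, even after taking the product over $\KK$.

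\begin{lemma}\label{L:two}
Let $L/\QQ$ be a finite Galois extension whose ramification index at $r$ is a power of $2$. There are admissible $\pi_1,\pi_2$ whose norms are unramified in $L$ and have the same Frobenius class there, and such that
\[
\prod_{k\in\KK}\chi(\re\pi_1^{eJ/k})=1,\qquad \prod_{k\in\KK}\chi(\re\pi_2^{eJ/k})=-1.
\]
\end{lemma}

\begin{proof}
Let $T_N$ be the Chebyshev polynomial, defined by $T_N((\zeta+\zeta^{-1})/2)=(\zeta^N+\zeta^{-N})/2$, and put
\[
W=\prod_{k\in\KK}T_{4eJ/k}.
\]
If $\zeta\in\overline\FF_r$ has order $16eJ$, then $(\zeta+\zeta^{-1})/2$ is a simple root of $T_{4eJ}$. It is not a root of any other factor of $W$, and it is not $\pm 1$. Hence each of $1-X^2$, $W(X)$ and $(1-X^2)W(X)$ has a simple root. Weil's bound \cite[Theorem 11.23]{ik} gives
\[
\sum_{X\in\FF_r}\big(1+\chi(d(1-X^2))\big)\big(1-\chi(W(X))\big)=r+O_J(\sqrt r\,).
\]
The roots of these polynomials contribute $O_J(1)$. As $r$ is large, there are $X,Y\in\FF_r$ with $X^2+dY^2=1$ and $\chi(W(X))=-1$.

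The element $u=X+Y\sqrt{-d}$ of $\OO_F/r$ has norm $1$. By \eqref{eq:r}, the group of elements of norm $1$ has order $r+1\equiv 2\pmod 4$ if $d>1$, and order $r-1\equiv 4\pmod 8$ if $d=1$. In either case $u^4$ has odd order. Choose $\alpha,\beta\in\OO_F$ with
\[
\alpha\equiv 1+2\sqrt{-d},\quad \beta\equiv 1\pmod 8,\qquad\qquad \alpha\equiv 1,\quad\beta\equiv u^4\pmod r.
\]

Let $R$ be the ray class field of $F$ modulo $8r$. The Artin symbol of $(\beta)$ in $\mathrm{Gal}(R/F)$ has odd order, and it lies in the product of the inertia groups above $r$. The image of this product in $\mathrm{Gal}((R\cap LF)/F)$ is a $2$-group. So the symbol of $(\beta)$ is trivial on $R\cap LF$. It follows that there are $\sigma_1,\sigma_2\in\mathrm{Gal}(LR/F)$ which agree on $L$ and restrict on $R$ to the symbols of $(\alpha)$ and $(\alpha\beta)$.

By Chebotarev's theorem, $\sigma_1$ and $\sigma_2$ are Frobenius elements of primes of $F$ of degree one and of arbitrarily large norm. These primes have generators $\pi_1\equiv\alpha$ and $\pi_2\equiv\alpha\beta$ modulo $8r$. Both generators are admissible, and their norms have the same Frobenius class in $L$. Finally, $\re\pi_1^N\equiv 1$ and $\re\pi_2^N\equiv T_{4N}(X)$ modulo $r$ for every $N$. The two products are therefore $1$ and $\chi(W(X))=-1$.
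\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $L$ be the field attached to $g$ by Lemma \ref{L:frob}. Take $\pi_1,\pi_2$ from Lemma \ref{L:two}, with norms $y_1,y_2$. Then $c(ey_1^j)\equiv c(ey_2^j)\pmod 2$ for every $j$. Multiplying the identities of Lemma \ref{L:parity} over $k\in\KK$ and over both primes, we obtain
\[
\sum_{k\in\KK}P_{J/k}(y_1)+\sum_{k\in\KK}P_{J/k}(y_2)\equiv 1\pmod 2.
\]
So one of the two sums is odd, and some prime $p$ makes an odd contribution to it. We have $p\equiv 1\pmod 8$, and Lemma \ref{L:class} shows that the class group of $\QQ(\sqrt{-dp}\,)$ contains an element of order $m$.
\end{proof}

\section{The other residue class}\label{S3}

We now prove Theorem \ref{T2}. Let $d>1$ and $F=\QQ(\sqrt d\,)$, and denote conjugation in $F$ by a prime. We keep $J$ and $\KK$, but choose $A,B,e$ differently.

Let $a+w\sqrt d$ be the fundamental solution of $a^2-dw^2=1$. Put $e=1$ if $a$ is odd and $e=2$ if $a$ is even. The integers $e(a\pm1)/2$ are coprime, and their product is $d$ times a square. So we can write
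\[
e(a+1)/2=Az_0^2,\qquad e(a-1)/2=Bx_0^2,\qquad AB=4^bd,
\]
with $A$ squarefree, $z_0,x_0>0$ and $x_0$ odd. The number $\kappa=(z_0\sqrt A+x_0\sqrt B)/\sqrt e$ satisfies
\[
\kappa^2=a+w\sqrt d,\qquad \kappa-\kappa^{-1}=2x_0\sqrt{B/e}.
\]
If $e=2$, then $AB$ is odd. If $e=1$, then $A>1$, since otherwise $\kappa$ would be a smaller solution of Pell's equation. Thus \eqref{eq:ABe} holds.

\medskip

The role of $\nu$ is now played by the Hurwitz class number $H(n)$. Put $H^*(n)=H(n)$ if $n$ is a positive integer with $n\equiv 7\pmod 8$, and $H^*(n)=0$ otherwise. For such an $n=n_0x^2$, with $n_0$ squarefree, we have
\[
H(n)=h(-n_0)\sum_{\delta\mid x}\mu(\delta)\Big(\frac{-n_0}{\delta}\Big)\sigma_1(x/\delta).
\]
By genus theory, the class number $h(-n_0)$ is odd exactly when $n_0$ is prime. Hence $H^*(n)$ is odd if and only if
\begin{equation}\label{eq:H}
n=px^2,\qquad p\equiv 7\ (\mathrm{mod}\ 8)\text{ prime},\quad x\text{ odd},\quad v_p(x)\text{ even}.
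\end{equation}

The modular form we need is a variant of one constructed by Hirzebruch and Zagier \cite[Chapter 2]{hz}. Write $v=\operatorname{Im}\tau$. By a theorem of Zagier \cite{zagier}, the function
\[
\sum_{n\geq 0}H(n)q^n+\frac 1{16\pi\sqrt v}\sum_{x\in\ZZ}q^{-x^2}\int_1^\infty u^{-3/2}\exp(-4\pi x^2vu)\,du
\]
transforms like a modular form of weight $3/2$ on $\Gamma_0(4)$. Let $\mathcal H^*$ be the sum of its terms with exponent congruent to $7$ modulo $8$. This is a linear combination of translates by multiples of $1/8$. So $\theta(A\tau)\mathcal H^*(B\tau)=\sum a_N(v)q^N$ transforms with weight $2$ under some $\Gamma_1(M)$, and at each cusp it equals a constant plus $O(v^{-1/2})$.

For a function with these two properties, holomorphic projection (see \cite[Chapter IV]{gz} and \cite{mertens}) shows that the numbers
\[
c(N)=\lim_{\epsilon\to0^+}4\pi N\int_0^\infty a_N(v)\exp(-4\pi Nv)\,v^\epsilon\,dv\qquad(N\geq 1)
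\]
are the Fourier coefficients of an element of $M_2(\Gamma_1(M))+\CC E_2$. A pair of integers $(z,x)$ with $x$ odd and $Az^2-Bx^2=N$ contributes
\[
\frac N{8\sqrt B}\int_1^\infty u^{-3/2}(Bx^2u+N)^{-1/2}\,du=\frac{|z|\sqrt A-|x|\sqrt B}{4\sqrt B}.
\]
These terms are positive and form finitely many convergent geometric series, so the limit may be taken term by term. If $N=ey^j$ with $y$ odd and $j$ even, then $H^*(N/B)=0$, and we obtain
\begin{equation}\label{eq:hz}
\frac{c(N)}2=\sum_{z>0}H^*\Big(\frac{N-Az^2}B\Big)+\frac1{2\sqrt B}\sum_{\substack{z,x>0,\ x\text{ odd}\\ Az^2-Bx^2=N}}\big(z\sqrt A-x\sqrt B\,\big).
\end{equation}
For $j\geq 2$, let $I_j(y)$ be the part of the last term of \eqref{eq:hz} in which $y\nmid z$. Put $s=2b+5$.

\begin{lemma}\label{L:wall}
We have $c(e)=e/(2Bx_0)$. Moreover, let $\pi\in\OO_F$ be totally positive, with $\pi\equiv 1\pmod{2^s}$ and with prime norm $y\nmid 2d$. Define $t\in\RR$ by $\pi/\pi'=\kappa^{2t}$. Then, for even $j\geq 2$,
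\[
I_j(y)\equiv
\begin{cases}
c(e) & \text{if } 0<jt<1,\\
c(e)+1 & \text{if } 1<jt<3
\end{cases}
\pmod 2.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\ZZ[\sqrt{AB}\,]$. This ring contains $2^{b+1}\OO_F$, so $\pi\in 1+2\Lambda$. For integers $z,x$ write
\[
\lambda=\frac{z\sqrt A+x\sqrt B}{\sqrt e},\qquad \lambda^*=\frac{z\sqrt A-x\sqrt B}{\sqrt e}.
\]
As in the proof of Lemma \ref{L:class}, the numbers $\lambda$ form a $\Lambda$-module, and the product of two of them with $\lambda\lambda^*$ an odd integer lies in $\Lambda$. In particular $\kappa^2\in\Lambda$. Since $\Lambda\subseteq\ZZ[\sqrt d\,]$, the totally positive units of $\Lambda$ are the powers of $\kappa^2$. Every number $\kappa^{2i+1}\pi^j$, with $i\in\ZZ$ and $j\geq 0$, has odd coordinate $x$. This is automatic if $e=2$, and it follows from $\kappa^{\pm2},\pi\in 1+2\Lambda$ if $e=1$.

If $z,x>0$ and $\lambda\lambda^*=1$, then $\lambda\kappa^{-1}=\lambda\kappa^*$ is a totally positive unit of $\Lambda$. So $\lambda=\kappa^{2i+1}$ with $i\geq 0$. The first sum in \eqref{eq:hz} is empty for $N=e$, and thus
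\[
c(e)=\sqrt{e/B}\,\sum_{i\geq0}\kappa^{-2i-1}=\frac{\sqrt{e/B}}{\kappa-\kappa^{-1}}=\frac e{2Bx_0}.
\]

Now suppose that $z>0$, $y\nmid z$ and $\lambda\lambda^*=y^j$. Then $\lambda\kappa^{-1}\in\Lambda$ is totally positive, has norm $y^j$, and is not divisible by $y$. For exactly one choice of the sign of $x$, it is $\pi^j$ times a totally positive unit. This unit lies in $\Lambda$, because $\pi\equiv1\pmod{2^s}$. Hence the terms of $I_j(y)$ correspond bijectively to the numbers $\lambda_i=\kappa^{2i+1}\pi^j$ with $i\in\ZZ$, and
\[
I_j(y)=\frac{\sqrt e}{2\sqrt B}\sum_{i\in\ZZ}\min(\lambda_i,\lambda_i^*).
\]
Here $\lambda_i>\lambda_i^*$ if and only if $2i+1+jt>0$. If $0<jt<1$, summing two geometric series gives
\[
I_j(y)=\frac{\sqrt e}{2\sqrt B}\cdot\frac{\pi^j+\pi'^j}{\kappa-\kappa^{-1}}=\frac{e\,(\pi^j+\pi'^j)}{4Bx_0}.
\]
The last expression is congruent to $c(e)$ modulo $2$, by the choice of $s$. If $1<jt<3$, the only change is that $\lambda_{-1}$ is replaced by $\lambda_{-1}^*$. This lowers the same expression by the coordinate $x$ of $\lambda_{-1}$, which is odd.
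\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $L$ be the field attached by Lemma \ref{L:frob} to the form with coefficients $c(N)$. Let $\Omega$ be a Galois number field that contains $L$, $F$, and the ray class field modulo $p$ of $\QQ(\sqrt{-dp}\,)$ for every prime $p\geq 7$ dividing $dJ$.

By Hecke's equidistribution theorem \cite{hecke}, every nonempty open cone in $\Omega\otimes\RR$ contains generators $\Pi\equiv1\pmod{2^s}$ of infinitely many prime ideals of degree one. Taking $\pi=N_{\Omega/F}(\Pi)$ for a suitable cone, we obtain an element as in Lemma \ref{L:wall} with
\[
1/J<t<3/J,
\]
whose norm $y\nmid 2dM$ splits completely in $\Omega$. Note that $y\equiv 1\pmod{2^s}$.

Let $P_j(y)$ now be the number of triples $(p,z,x)$ such that $p\equiv 7\pmod 8$ and $(z,x)$ is a solution of \eqref{eq:sol} of level $j$, with $x$ odd and $v_p(x)$ even. Since $y\equiv 1\pmod 8$, condition \eqref{eq:H} shows that $H^*(y^2n)\equiv H^*(n)\pmod 2$ for integers $n$. Separating the terms of \eqref{eq:hz} with $y\mid z$, we get for even $j\geq 2$
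\[
\frac{c(ey^j)-y\,c(ey^{j-2})}2\equiv P_j(y)+I_j(y)\pmod 2.
\]
By Lemma \ref{L:frob}$(i)$, the left-hand side is congruent to
\[
c(e)-\tfrac12(y-1)(j-1)c(e)\equiv c(e)\pmod 2.
\]
Lemma \ref{L:wall} now shows that $P_J(y)$ is odd, and that $P_{J/k}(y)$ is even for every $k\in\KK$ with $k\geq 3$. Therefore some prime $p\equiv7\pmod 8$ makes an odd contribution to $\sum_{k\in\KK}P_{J/k}(y)$.

It remains to check that $p\nmid dJ$. Suppose otherwise, and take a solution of \eqref{eq:sol} for $p$, with $(\eta^2)=\yy^{2j}$ in $K=\QQ(\sqrt{-dp}\,)$. By the choice of $\Omega$ we have $\yy=(\beta)$ with $\beta\equiv1\pmod p$, and so $y\equiv 1\pmod p$. Thus $\eta^2=\zeta\beta^{2j}$ for a root of unity $\zeta\in K$. By \eqref{eq:eta}, $\zeta$ is congruent to $1$ modulo a prime above $p$. As $p\geq 7$, this forces $\zeta=1$ and $\eta\in K$, which is false.

Hence $p\nmid 2dJy$, and Lemma \ref{L:class} gives an ideal class of order $m$ in $\QQ(\sqrt{-dp}\,)$.
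\end{proof}

\begin{thebibliography}{99}

\bibitem{ac}
N.~C. Ankeny and S.~Chowla, \emph{On the divisibility of the class number of quadratic fields}, Pacific J. Math. \textbf{5} (1955), 321--324.

\bibitem{bl}
D.~Byeon and S.~Lee, \emph{Divisibility of class numbers of imaginary quadratic fields whose discriminant has only two prime factors}, Proc. Japan Acad. Ser. A \textbf{84} (2008), 8--10.

\bibitem{cl}
H.~Cohn and J.~C. Lagarias, \emph{On the existence of fields governing the $2$-invariants of the classgroup of $\QQ(\sqrt{dp})$ as $p$ varies}, Math. Comp. \textbf{41} (1983), 711--730.

\bibitem{ddt}
H.~Darmon, F.~Diamond and R.~Taylor, \emph{Fermat's Last Theorem}, Current Developments in Mathematics 1995, International Press, 1--154.

\bibitem{dickson}
L.~E. Dickson, \emph{History of the theory of numbers}, vol.~I, Carnegie Institution, Washington, 1919.

\bibitem{dmw}
C.~Dominguez, S.~J. Miller and S.~Wong, \emph{Quadratic fields with cyclic $2$-class groups}, J. Number Theory \textbf{133} (2013), 926--939.

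\bibitem{fi}
J.~Friedlander and H.~Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. \textbf{148} (1998), 945--1040.

\bibitem{gz}
B.~H. Gross and D.~B. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem{hecke}
E.~Hecke, \emph{Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II}, Math. Z. \textbf{6} (1920), 11--51.

\bibitem{hz}
F.~Hirzebruch and D.~Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. \textbf{36} (1976), 57--113.

\bibitem{ik}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{koymans}
P.~Koymans, \emph{The $16$-rank of $\QQ(\sqrt{-p})$}, Algebra Number Theory \textbf{14} (2020), 37--65.

\bibitem{km}
P.~Koymans and D.~Milovic, \emph{On the $16$-rank of class groups of $\QQ(\sqrt{-2p})$ for primes $p\equiv1\bmod 4$}, Int. Math. Res. Not. (2019), 7406--7427.

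\bibitem{km-spins}
P.~Koymans and D.~Milovic, \emph{Joint distribution of spins}, Duke Math. J. \textbf{170} (2021), 1723--1755.

\bibitem{mertens}
M.~H. Mertens, \emph{Eichler--Selberg type identities for mixed mock modular forms}, Adv. Math. \textbf{301} (2016), 359--382.

\bibitem{milovic-inf}
D.~Milovic, \emph{The infinitude of $\QQ(\sqrt{-p})$ with class number divisible by $16$}, Acta Arith. \textbf{178} (2017), 201--233.

\bibitem{milovic}
D.~Milovic, \emph{On the $16$-rank of class groups of $\QQ(\sqrt{-8p})$ for $p\equiv-1\bmod 4$}, Geom. Funct. Anal. \textbf{27} (2017), 973--1016.

\bibitem{nagell}
T.~Nagell, \emph{\"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922), 140--150.

\bibitem{serre}
J.-P. Serre, \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976), 227--260.

\bibitem{smith}
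A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{stevenhagen}
P.~Stevenhagen, \emph{Ray class groups and governing fields}, Publ. Math. Fac. Sci. Besan\c{c}on, 1989.

\bibitem{zagier}
D.~Zagier, \emph{Nombres de classes et formes modulaires de poids $3/2$}, C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 883--886.

\end{thebibliography}

\end{document}
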